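\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{reduction}[thm]{Reduction}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cl}{\overline}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\fed}{\operatorname{fed}}
\newcommand{\fced}{\operatorname{fced}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\phi}{\varphi}

\title[Essential dimension of fundamental groups]{On the essential dimension of the fundamental group of a hyperbolic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

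\begin{document}

\begin{abstract}
Let $k$ be a finitely generated field of characteristic $0$ and $X$ be a hyperbolic curve over $k$. A.~Vistoli observed that, by Grothendieck's section conjecture, the \'etale fundamental group of $X$ ought to have essential dimension $1$. G.~Bresciani introduced the fce dimension in order to make this prediction precise, and proved the analogous statements for tori and abelian varieties. We prove the prediction for every hyperbolic curve. We also prove it for the geometrically pro-$\ell$ fundamental group, for which the section conjecture is false. More precisely, we show that a Galois section of $X$ over a finitely generated extension of $k$ is constant, is cuspidal, or comes from a rational point. The main step is to show that a topologically finitely generated, Galois stable subgroup of the geometric fundamental group is trivial, cuspidal or open. As an application we remove the openness hypothesis from Mochizuki's theorem on homomorphisms of fundamental groups over $k$. It follows that a projective hyperbolic curve satisfies Grothendieck's Hom conjecture if and only if it satisfies the section conjecture over the same field.
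\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finitely generated extension of $\Q$ and $X$ be a hyperbolic curve over $k$. In other words, $X$ is obtained from a smooth projective geometrically connected curve of genus $g$ by removing a finite \'etale subscheme of degree greater than $2-2g$. Fix a non-empty set of primes $\Sigma$. The \'etale fundamental group of $X$ gives rise to an exact sequence
\begin{equation} \label{e.pi}
1 \longrightarrow \Delta \longrightarrow \Pi \longrightarrow G_k \longrightarrow 1,
\end{equation}
where $G_k = \Gal(\cl{k}/k)$, $\Delta$ is the maximal pro-$\Sigma$ quotient of $\pi_1(X_{\cl{k}})$, and $\Pi$ is the corresponding quotient of $\pi_1(X)$.

Let $K/k$ be a field extension, with algebraic closure $\cl{K} \supset \cl{k}$. By a \emph{section over $K$} we mean a continuous homomorphism $s \colon G_K \to \Pi$ lifting the restriction map $G_K \to G_k$. We write $\Sec(K)$ for the set of $\Delta$-conjugacy classes of sections over $K$. These are the isomorphism classes of $K$-points of the pro-$\Sigma$ fundamental gerbe of $X$; see~\cite{bv}. If $X$ has a $k$-point, they are the isomorphism classes of torsors over $K$ under the pro-$\Sigma$ fundamental group scheme. Functoriality of $\pi_1$ gives a map
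\[ \kappa_K \colon X(K) \longrightarrow \Sec(K). \]
We call $s$ \emph{geometric} if its class is in the image of $\kappa_K$, \emph{cuspidal} if $s(G_K)$ lies in the decomposition group of a cusp, and \emph{constant} if $s$ is trivial on $G_{K\cl{k}}$.

When $\Sigma$ is the set of all primes and $K/k$ is finitely generated, Grothendieck's section conjecture~\cite{grothendieck} predicts that every section is geometric or cuspidal. A.~Vistoli pointed out that a section should then depend on at most one parameter. Recall that the essential dimension $\ed(s)$ is the least transcendence degree over $k$ of an intermediate field of $K/k$ to which the class of $s$ descends. G.~Bresciani~\cite[Theorem A]{bresciani-ed} showed that every infinite pro-finite \'etale group scheme has infinite essential dimension in the usual sense. This led him to define the \emph{finite type essential dimension} and the \emph{fce dimension}. In our setting they are
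\[ \fed(\Pi) = \sup_s \, \ed(s) \quad \text{and} \quad \fced(\Pi) = \sup_{s,\, V} \, \ed(s_V). \]
Here $s$ ranges over the sections over finitely generated extensions of $k$, $V$ ranges over the open subgroups of $\Delta$ which are normal in $\Pi$, and $s_V \colon G_K \to \Pi/V$ is the reduction of $s$, taken up to conjugation by $\Delta/V$. Vistoli's observation now takes the following form.

\begin{conj} \label{conj.main}
Let $X$ be a hyperbolic curve over a finitely generated extension of $\Q$, and let $\Sigma$ be the set of all primes. Then $\fced(\Pi) = 1$.
\end{conj}

The problem of proving this without assuming the section conjecture is raised in~\cite[Section 1.2]{bresciani-ed}, as a test of the latter. Bresciani proved that the fce dimension of the fundamental group equals the dimension of the variety for torsors under tori and, using Faltings' theorem, for torsors under abelian varieties~\cite[Theorems C and D]{bresciani-ed}. For curves, the difficulty is to control the closed subgroup
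\[ N = s(G_{K\cl{k}}) \subset \Delta. \]
If $N$ is open, then $s$ is geometric by a theorem of S.~Mochizuki~\cite{mochizuki}. Procyclic subgroups on which the Galois group acts by the cyclotomic character can be handled by the weight argument of H.~Nakamura~\cite{nakamura}. Neither result excludes, for example, a subgroup $N \simeq \Z_{\ell}$ of weight $-1$. Such subgroups do occur in the fundamental group of an elliptic curve with complex multiplication.

There has been recent progress on the section conjecture itself. M.~Luo and T.~Watanabe~\cite{lw} treat generic pointed curves of genus $\geqslant 3$, and the preprint~\cite{powers} concerns function fields of powers of curves. A proof of the section conjecture for projective curves over $p$-adic fields, with consequences for some curves over number fields, has been announced in~\cite{openai}. We do not use these results. Note also that the section conjecture is false for $\Sigma = \{ \ell \}$, by a theorem of Y.~Hoshi~\cite{hoshi}. Our main result proves Conjecture~\ref{conj.main} and extends it to every $\Sigma$.

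\begin{thm} \label{thm.main}
Let $k$ be a finitely generated extension of $\Q$, $X$ be a hyperbolic curve over $k$, and $\Sigma$ be a non-empty set of primes. Then

\smallskip
(a) $\fced(\Pi) = 1$. If $X$ is projective, then also $\fed(\Pi) = 1$.

\smallskip
(b) Every section over a finitely generated extension of $k$ is constant, cuspidal or geometric.
\end{thm}

We will deduce Theorem~\ref{thm.main} from a statement about subgroups of $\Delta$, which holds in every characteristic. Let us call a closed subgroup $N \subset \Delta$ \emph{stable} if its normalizer in $\Pi$ has open image in $G_k$.

\begin{thm} \label{thm.stable}
Let $X$ be a hyperbolic curve over a field $k$ which is finitely generated over its prime field, and assume that $\operatorname{char}(k) \notin \Sigma$. Let $N \subset \Delta$ be a topologically finitely generated stable subgroup. Then $N$ is trivial, is contained in the inertia group of a cusp, or is open in $\Delta$.
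\end{thm}

Thus Frobenius behaves like a pseudo-Anosov automorphism of a surface group; compare the theorem of G.~P.~Scott and G.~A.~Swarup~\cite{scott-swarup}. The essential case of Theorem~\ref{thm.stable} is that of a projective curve over a finite field. Given a non-trivial $N$ of infinite index, we use the Golod--Shafarevich inequality to build \'etale covers of unbounded degree over one finite field, in which a single eigenvalue of Frobenius accounts for a fixed positive fraction of the first homology. This contradicts an estimate of Drinfeld--Vl\u{a}du\c{t} type.

Sections~\ref{sect.stable}--\ref{sect.proof-stable} contain the proof of Theorem~\ref{thm.stable}. In Sections~\ref{sect.open} and~\ref{sect.proof-main} we prove Theorem~\ref{thm.main}, by studying first the inertia groups of divisorial valuations of $K$ and then the whole of $G_{K\cl{k}}$. In Section~\ref{sect.hom} we apply Theorem~\ref{thm.main} to Grothendieck's Hom conjecture.

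\section{Stable subgroups}
\label{sect.stable}

In Sections~\ref{sect.stable}--\ref{sect.proof-stable}, $k$ is finitely generated over its prime field, $\cl{k}$ is a separable closure of $k$, and $\operatorname{char}(k) \notin \Sigma$. Subgroups of profinite groups are closed, and generators are topological generators.

Recall that $\Delta$ is the pro-$\Sigma$ completion of the fundamental group of a Riemann surface with the same genus and the same number of punctures as $X_{\cl{k}}$; see~\cite[XIII, 2.12]{sga1}. In particular, the geometric pro-$\ell$ fundamental group of a projective curve of genus $g \geqslant 1$ is torsion-free, has a presentation with $2g$ generators and one relation, and cannot be generated by fewer than $2g$ elements.

An open subgroup $U \subset \Delta$ corresponds to a connected finite \'etale cover $X_U \to X_{\cl{k}}$, and $U$ is the pro-$\Sigma$ fundamental group of $X_U$. We denote the genus of the smooth compactification of $X_U$ by $g_U$. For $\ell \in \Sigma$, we denote the pro-$\ell$ fundamental group of this compactification by $P_{\ell}(U)$. It is a quotient of $U$. Given a subgroup $N \subset \Delta$, we set
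\[ N_{U, \ell} = \text{the image of $N \cap U$ in $P_{\ell}(U)$.} \]
If $V \subset U$ is open, then the map $V \to P_{\ell}(U)$ factors through $P_{\ell}(V)$.

There is an open subgroup $\Pi_U \subset \Pi$ such that $\Pi_U \cap \Delta = U$. For example, one can take $\Pi_U = UW$, where $W$ is an open normal subgroup of $\Pi$ with $W \cap \Delta \subset U$. The group $\Pi_U$ defines a model of $X_U$, and hence of its compactification, over a finite separable extension of $k$. We may therefore speak of stable subgroups of $U$ and of $P_{\ell}(U)$. The choice of $\Pi_U$ does not matter, because stability is unaffected by a finite separable extension of the base field.

\begin{lem} \label{lem.stable}
Let $N \subset \Delta$ be a stable subgroup, $U \subset \Delta$ be an open subgroup and $\ell \in \Sigma$. Then $N \cap U$ is stable in $U$, and $N_{U, \ell}$ is stable in $P_{\ell}(U)$.
\end{lem}

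\begin{proof}
Let $D$ be the normalizer of $N$ in $\Pi$. Then $D \cap \Pi_U$ normalizes $N \cap \Pi_U = N \cap U$. It is open in $D$, so its image in $G_k$ is open. This proves the first assertion. The second follows by passing to the quotient of $\Pi_U$ by the kernel of $U \to P_{\ell}(U)$.
\end{proof}

\begin{lem} \label{lem.genus}
Let $N$ be a subgroup of $\Delta$ such that $N_{U, \ell} \neq 1$. Then there is an open subgroup $V \subset U$ with $g_V \geqslant 2$ and $N_{V, \ell} \neq 1$.
\end{lem}

\begin{proof}
Since $P_{\ell}(U) \neq 1$, we have $g_U \geqslant 1$. The group $P_{\ell}(U)$ is torsion-free, so $N_{U, \ell}$ is infinite. Hence for every open $V \subset U$ the image of $N \cap V$ in $P_{\ell}(U)$ is non-trivial, and so $N_{V, \ell} \neq 1$.

It remains to find $V$ with $g_V \geqslant 2$ when $g_U = 1$. In this case $X_U$ has a cusp, because it is hyperbolic. A cyclic \'etale cover of degree $\ell$ of the compactification has at least two cusps. It therefore has a cyclic cover of degree $\ell$ which is ramified at some cusps and nowhere else. This last cover has genus $\geqslant 2$.
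\end{proof}

\section{Cusps}
\label{sect.cusps}

Let $\mathcal C_U$ be the finite set of cusps of $X_U$, and let $\mathcal C = \varprojlim \mathcal C_U$. This set is empty if $X$ is projective and infinite otherwise. The group $\Pi$ acts on $\mathcal C$. The stabilizer $D_c$ of $c \in \mathcal C$ is the decomposition group of $c$, and
\[ I_c = D_c \cap \Delta \simeq \prod_{\ell \in \Sigma} \Z_{\ell}(1) \]
is its inertia group. The following lemma is a variant of well-known criteria for recognizing inertia groups in finite covers; cf.~\cite{nakamura, hm}. It makes no assumption of finite generation.

\begin{lem} \label{lem.cusps}
Let $N$ be a non-trivial subgroup of $\Delta$. Assume that $N_{U, \ell} = 1$ for every open subgroup $U \subset \Delta$ and every $\ell \in \Sigma$. Then there is a cusp $c \in \mathcal C$ such that the normalizer of $N$ in $\Pi$ is contained in $D_c$. In particular, $N \subset I_c$.
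\end{lem}

\begin{proof}
By an $\ell$-element we mean an element which generates a non-trivial pro-$\ell$ group.

\smallskip
{\bf Claim:} Every $\ell$-element $\gamma \in N$ fixes a point of $\mathcal C$.

\smallskip
Suppose not. An inverse limit of non-empty finite sets is non-empty, so $\gamma$ has no fixed point in $\mathcal C_U$ for some open normal subgroup $U \subset \Delta$. After shrinking $U$ we may assume that $\gamma \notin U$. Let $V$ be the subgroup generated by $U$ and $\gamma$. Then $V/U$ is a non-trivial cyclic $\ell$-group, generated by the image of $\gamma$. The stabilizer in $V/U$ of any cusp of $X_U$ is a proper subgroup, so it lies in the unique subgroup of index $\ell$. Hence the intermediate cover of $X_U \to X_V$ which has degree $\ell$ over $X_V$ is unramified at the cusps. It defines a homomorphism $P_{\ell}(V) \to \Z/\ell\Z$ which is non-trivial on $\gamma$. This contradicts $N_{V, \ell} = 1$ and proves the claim.

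Since $N \neq 1$, it contains an $\ell$-element $\gamma$ for some $\ell \in \Sigma$. Choose $c \in \mathcal C$ fixed by $\gamma$. Suppose that $n \in \Pi$ normalizes $N$ and that $c' = n \cdot c$ is different from $c$. Then $\gamma' = n \gamma n^{-1}$ is an $\ell$-element of $N \cap I_{c'}$.

Choose an open normal subgroup $U \subset \Delta$ such that $|\mathcal C_U| \geqslant 4$ and the images $b, b' \in \mathcal C_U$ of $c, c'$ are distinct. Let $H$ be the maximal abelian pro-$\ell$ quotient of $U$. The loops around the cusps give elements $e_a \in H$, for $a \in \mathcal C_U$. Every $\Z_{\ell}$-linear relation between them is a multiple of $\sum_a e_a = 0$, so any three of them are linearly independent. The pro-$\ell$ part of an inertia subgroup of $U$ above $a$ maps isomorphically onto $\Z_{\ell} e_a$.

Set $m = [\Delta : U]$. The elements $\gamma^m$ and $(\gamma')^m$ of $N \cap U$ map to $u e_b$ and $u' e_{b'}$ in $H$, where $u, u' \neq 0$. Let $y \in N \cap U$ be the pro-$\ell$ component of $\gamma^m (\gamma')^m$ in the procyclic group generated by this product. The image of $y$ in $H$ is $u e_b + u' e_{b'} \neq 0$. By the claim, $y$ lies in an inertia group, so $u e_b + u' e_{b'} \in \Z_{\ell} e_a$ for some $a \in \mathcal C_U$. This is a non-trivial relation between at most three of the elements $e_a$, a contradiction.
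\end{proof}

\section{Eigenvalues of Frobenius}
\label{sect.eigenvalues}

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, and let $J$ be its Jacobian. By the eigenvalues of Frobenius we mean the $2g$ roots of the characteristic polynomial of Frobenius on $T_{\ell} J$, where $\ell \nmid q$. This polynomial has integer coefficients.

For fixed $q$, the multiplicity of an eigenvalue is $o(g)$. This is known from the work of M.~Tsfasman and S.~Vl\u{a}du\c{t}~\cite{tv} and of J.-P.~Serre~\cite{serre-hecke}. We include a short proof, which follows the method of V.~Drinfeld and S.~Vl\u{a}du\c{t}~\cite{dv}.

\begin{lem} \label{lem.multiplicity}
For every prime power $q$ and every integer $h \geqslant 1$ there is a constant $A(q, h)$ with the following property. If a curve of genus $g$ over $\F_q$ has an eigenvalue of Frobenius of multiplicity $m$, then
\[ hm \leqslant 4g + 2A(q, h). \]
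\end{lem}

\begin{proof}
By Weil's theorem the eigenvalues have the form $q^{1/2} e^{i \theta_j}$, with $\theta_1, \ldots, \theta_{2g}$ real, and
\[ t_n := \sum_{j} e^{i n \theta_j} = q^{n/2} + q^{-n/2} - q^{-n/2} \, |C(\F_{q^n})| \]
for every $n \geqslant 1$. Set $c_n = 2(1 - n/h)$. The Fej\'er kernel
\[ F(\theta) = 1 + \sum_{n=1}^{h-1} c_n \cos(n\theta) = \frac{1}{h} \Big| \sum_{n=0}^{h-1} e^{i n \theta} \Big|^2 \]
is non-negative, and $F(0) = h$. Since $t_n$ is real, for every real $\alpha$ we have
\[ S(\alpha) := \sum_j F(\theta_j - \alpha) = 2g + \sum_{n=1}^{h-1} c_n t_n \cos(n \alpha). \]
Let
\[ A = A(q,h) = \sum_{n=1}^{h-1} c_n (q^{n/2} + q^{-n/2}) \quad \text{and} \quad B = \sum_{n=1}^{h-1} c_n q^{-n/2} \, |C(\F_{q^n})|. \]
All terms in these two sums are non-negative. From $S(0) = 2g + A - B \geqslant 0$ we obtain $B \leqslant 2g + A$. Thus $S(\alpha) \leqslant 2g + A + B \leqslant 4g + 2A$ for every $\alpha$. If $q^{1/2} e^{i\alpha}$ has multiplicity $m$, then $S(\alpha) \geqslant hm$, and the lemma follows.
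\end{proof}

\section{Curves over finite fields}
\label{sect.finite}

In this section we prove the following special case of Theorem~\ref{thm.stable}.

\begin{prop} \label{prop.finite}
Assume that $k$ is finite, $X$ is projective and $\Sigma = \{ \ell \}$. Then every finitely generated stable subgroup $N \subset \Delta$ is trivial or open.
\end{prop}

We will use the Golod--Shafarevich inequality~\cite[Theorem 3.9.7]{nsw}: a non-trivial finite $\ell$-group $\Gamma$ satisfies
\begin{equation} \label{e.gs}
\dim H^2(\Gamma, \F_{\ell}) > \tfrac{1}{4} \big( \dim H^1(\Gamma, \F_{\ell}) \big)^2.
\end{equation}
Its use to produce infinite towers of curves over a fixed finite field is classical; see~\cite{serre-points}. Our towers are subject to additional conditions, which depend on $N$.

Assume that $N$ is non-trivial and of infinite index. We write $\Phi(\,\cdot\,)$ for the Frattini subgroup. Let $\gamma_1, \ldots, \gamma_r$ be a minimal set of generators of the pro-$\ell$ group $N$, so that $r = \dim N/\Phi(N) \geqslant 1$. As before, $g$ denotes the genus of $X$.

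\begin{reduction} \label{red.finite}
We may assume that $k = \F_q$ and that

\smallskip
(i) the images of $\gamma_1, \ldots, \gamma_r$ in $\Delta/\Phi(\Delta)$ are linearly independent,

\smallskip
(ii) $g > r$ and $(g-r)^2 \geqslant 2g + 2r + 1$,

\smallskip
(iii) some lift $\phi \in \Pi$ of the Frobenius element of $G_k$ normalizes $N$ and acts trivially on $\Delta/\Phi(\Delta)$.
\end{reduction}

\begin{proof}
The group $N$ is the intersection of the open subgroups $U \subset \Delta$ containing it. Hence $H^1(N, \F_{\ell}) = \varinjlim H^1(U, \F_{\ell})$; see~\cite[Proposition 1.5.1]{nsw}. Since $H^1(N, \F_{\ell})$ is finite, the restriction map $H^1(U, \F_{\ell}) \to H^1(N, \F_{\ell})$ is surjective for all sufficiently small $U \supset N$. Dually, $N/\Phi(N) \to U/\Phi(U)$ is injective. The index $[\Delta : U]$ is unbounded, and hence so is $g_U = 1 + [\Delta : U](g-1)$, while $r$ does not depend on $U$. Replacing $X$ by a model of $X_U$ over a finite field, we obtain (i) and (ii). By Lemma~\ref{lem.stable}, $N$ remains stable.

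By stability, $N$ is normalized by an element $\phi \in \Pi$ which maps to a positive power of Frobenius. A positive power of $\phi$ acts trivially on the finite group $\Delta/\Phi(\Delta)$. We replace $\phi$ by this power, and $k$ by the finite extension whose Frobenius element is the image of $\phi$. This gives (iii).
\end{proof}

Let $J$ be the Jacobian of $X$. We identify $\Delta^{\rm ab}$ with $T_{\ell} J$ and $\Delta/\Phi(\Delta)$ with $J[\ell] = J(\cl{k})[\ell]$. Kummer theory gives an isomorphism
\[ J[\ell] = \operatorname{Pic}(X_{\cl{k}})[\ell] \longrightarrow \Hom(\Delta, \mu_{\ell}), \qquad a \mapsto \chi_a, \]
which is compatible with pullback to covers of $X$. Let $Q \subset J[\ell]$ be the $r$-dimensional subspace spanned by the images of $\gamma_1, \ldots, \gamma_r$. The characters $\chi_a$ with $a \in Q$ form an $r$-dimensional space. We can therefore choose $\delta_1, \ldots, \delta_r \in \Delta$ so that
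\begin{equation} \label{e.delta}
\text{for every non-zero $a \in Q$ there is a $j$ with $\chi_a(\delta_j) \neq 1$.}
\end{equation}
Let $x_1, \ldots, x_{2g}$ be the generators in a one-relator presentation of $\Delta$. Let $R_0$ be the closed normal subgroup of $\Delta$ generated by
\[ \gamma_1, \ldots, \gamma_r, \qquad \delta_1, \ldots, \delta_r, \qquad x_i^{-1} \phi x_i \phi^{-1} \quad (1 \leqslant i \leqslant 2g), \]
and set $\Gamma = \Delta/R_0$. The homomorphisms $\Delta \to \Gamma$ given by $x \mapsto x R_0$ and $x \mapsto \phi x \phi^{-1} R_0$ agree on the generators. Thus
\begin{equation} \label{e.phi}
\phi x \phi^{-1} \in x R_0 \quad \text{for every $x \in \Delta$.}
\end{equation}

\begin{lem} \label{lem.infinite}
The pro-$\ell$ group $\Gamma$ is infinite.
\end{lem}

\begin{proof}
By (iii), the elements $x_i^{-1} \phi x_i \phi^{-1}$ lie in $\Phi(\Delta)$. Hence
\[ \dim H^1(\Gamma, \F_{\ell}) \geqslant 2g - 2r > 0. \]
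On the other hand, $\Gamma$ is the quotient of a free pro-$\ell$ group by $2g + 2r + 1$ relations, so $\dim H^2(\Gamma, \F_{\ell}) \leqslant 2g + 2r + 1$. By (ii), the inequality~\eqref{e.gs} fails for $\Gamma$.
\end{proof}

Now let $R$ be an open normal subgroup of $\Delta$ containing $R_0$, and set $G = \Delta/R$. The closed subgroup generated by $\phi$ maps isomorphically onto $G_k \simeq \widehat{\Z}$, so $\Pi = \Delta \rtimes \widehat{\Z}$. By~\eqref{e.phi}, the projection $\Delta \to G$ extends to a homomorphism $\Pi \to G$ sending $\phi$ to $1$. This homomorphism defines an \'etale $G$-cover
\[ f \colon X' \longrightarrow X, \]
where $X'$ is geometrically connected over the same field $\F_q$.

Let $J'$ be the Jacobian of $X'$. Then $T_{\ell} J' = R^{\rm ab}$. The group $G$ acts on this module by conjugation, and Frobenius acts as conjugation by $\phi$. The two actions commute by~\eqref{e.phi}. The inclusion $R \subset \Delta$ induces the norm map $f_* \colon T_{\ell} J' \to T_{\ell} J$.

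\begin{lem} \label{lem.large}
The curve $X'$ has an eigenvalue of Frobenius of multiplicity $\geqslant |G|$.
\end{lem}

\begin{proof}
By construction $N \subset R$. Let $M$ be the image of $N$ in $T_{\ell} J'$. It is preserved by $\phi$. By (i), the images of $\gamma_1, \ldots, \gamma_r$ form a $\Z_{\ell}$-basis of $M$, and $f_*$ induces an isomorphism $M/\ell M \to Q$. Consider the $G$-equivariant map
\[ \theta \colon \Z_{\ell}[G] \otimes_{\Z_{\ell}} M \longrightarrow T_{\ell} J', \qquad \sigma \otimes m \mapsto \sigma(m), \]
where $G$ acts on the source through the first factor. Since $\phi$ commutes with $G$, we have $\theta \circ (1 \otimes \phi) = \phi \circ \theta$.

\smallskip
{\bf Claim:} $\theta$ is injective.

\smallskip
It is enough to prove that the reduction $\cl{\theta} \colon \F_{\ell}[G] \otimes M/\ell M \to J'[\ell]$ is injective. Suppose its kernel is non-zero. As $G$ is an $\ell$-group, the kernel then contains a non-zero $G$-fixed vector. Such a vector has the form $(\sum_{\sigma \in G} \sigma) \otimes m$, where $0 \neq m \in M/\ell M$. Set $a = f_*(m)$; this is a non-zero element of $Q$. Then
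\[ f^*(a) = f^* f_*(m) = \sum_{\sigma \in G} \sigma(m) = 0 \quad \text{in $J'[\ell]$.} \]
By Kummer theory, $\chi_a$ is trivial on $R$. Since $\delta_1, \ldots, \delta_r \in R$, this contradicts~\eqref{e.delta}, and the claim is proved.

Let $P$ be the characteristic polynomial of $\phi$ on $M$. It has degree $r \geqslant 1$. By the claim, $P^{|G|}$ divides the characteristic polynomial of Frobenius on $T_{\ell} J'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.finite}]
The genus of $X'$ is $1 + |G|(g-1) \leqslant g|G|$. Applying Lemmas~\ref{lem.multiplicity} and~\ref{lem.large} to $X'$, with $h = 4g+1$, we obtain
\[ (4g+1)|G| \leqslant 4g|G| + 2A(q, 4g+1). \]
Thus every finite quotient $G$ of $\Gamma$ has order at most $2A(q, 4g+1)$. This contradicts Lemma~\ref{lem.infinite}.
\end{proof}

\section{Proof of Theorem~\ref{thm.stable}}
\label{sect.proof-stable}

We first pass from finite fields to finitely generated fields.

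\begin{lem} \label{lem.specialization}
Proposition~\ref{prop.finite} holds over every finitely generated field $k$ of characteristic $\neq \ell$.
\end{lem}

\begin{proof}
After a finite separable extension of $k$, we may assume that $X(k) \neq \emptyset$ and that the normalizer of $N$ surjects onto $G_k$. Choose a normal integral scheme $S$ of finite type over $\Z[1/\ell]$, with function field $k$, over which $X$ extends to a smooth projective curve $\mathcal X \to S$ with geometrically connected fibers and a section. By~\cite[XIII, 4.3 and 4.4]{sga1} and the specialization theorem~\cite[X, 3.9]{sga1}, a quotient $\Pi_S$ of $\pi_1(\mathcal X)$ fits into an exact sequence
\[ 1 \longrightarrow \Delta \longrightarrow \Pi_S \longrightarrow \pi_1(S) \longrightarrow 1 \]
whose pullback to any point $t \in S$ is isomorphic to the sequence~\eqref{e.pi} for the fiber $\mathcal X_t$.

Since $S$ is normal, $G_k \to \pi_1(S)$ is surjective. Hence the normalizer of $N$ in $\Pi_S$ surjects onto $\pi_1(S)$, and $N$ is stable for every fiber $\mathcal X_t$. Now take $t$ to be a closed point and apply Proposition~\ref{prop.finite}.
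\end{proof}

We return to an arbitrary hyperbolic curve $X$ and an arbitrary set $\Sigma$. In the application to sections we will not know in advance that $N$ is finitely generated. For this reason we isolate the following criterion.

\begin{prop} \label{prop.open}
Let $N \subset \Delta$ be a stable subgroup, $\ell \in \Sigma$, and $U \subset \Delta$ be an open subgroup such that $g_U \geqslant 2$ and $N_{U, \ell} \neq 1$. Assume that there is an integer $d$ such that $N_{V, \ell}$ is generated by $d$ elements for every open subgroup $V$ with $N \cap U \subset V \subset U$. Then $N$ is open in $\Delta$.
\end{prop}

\begin{proof}
Let $V$ be as in the statement. Then $N \cap V = N \cap U$, so $N_{V, \ell}$ surjects onto $N_{U, \ell}$ and is non-trivial. It is stable by Lemma~\ref{lem.stable}, and it is finitely generated. By Lemma~\ref{lem.specialization}, applied to the compactification of $X_V$, it is open in $P_{\ell}(V)$. Thus $N_{V, \ell}$ is the pro-$\ell$ fundamental group of a projective curve of genus $\geqslant g_V$, and so $d \geqslant 2g_V$. By the Hurwitz formula,
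\[ [U : V] \leqslant [U : V](g_U - 1) \leqslant g_V - 1 < d. \]
The subgroups $V$ thus have bounded index, and their family is closed under finite intersections. Hence it has a smallest member. The intersection of the family is $N \cap U$, so $N \cap U$ is open.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.stable}]
Assume that $N \neq 1$. If all the groups $N_{U, \ell}$ are trivial, then $N$ lies in the inertia group of a cusp by Lemma~\ref{lem.cusps}. Otherwise Lemma~\ref{lem.genus} provides $U$ and $\ell$ with $g_U \geqslant 2$ and $N_{U, \ell} \neq 1$. The group $N \cap U$ is open in $N$, so it is generated by a finite number $d$ of elements. Proposition~\ref{prop.open} now shows that $N$ is open.
\end{proof}

\begin{rmk}
Finite generation cannot be dropped from Theorem~\ref{thm.stable}, as the commutator subgroup of $\Delta$ shows. Nor can hyperbolicity. If $E$ is an elliptic curve over a finite field and the characteristic polynomial of Frobenius splits over $\Q_{\ell}$, then $T_{\ell} E$ has a stable subgroup isomorphic to $\Z_{\ell}$.
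\end{rmk}

\section{Open sections}
\label{sect.open}

From now on $k$ is a finitely generated extension of $\Q$. Such a field is sub-$\ell$-adic for every prime $\ell$, so the following is a special case of~\cite[Theorem A]{mochizuki}.

\begin{thm}[Mochizuki] \label{thm.mochizuki}
Let $X$ be a hyperbolic curve over $k$ and $\Sigma = \{ \ell \}$. Let $K/k$ be a finitely generated extension such that $k$ is algebraically closed in $K$. Then $\kappa_K$ restricts to a bijection between $X(K) \setminus X(k)$ and the set of classes of sections over $K$ with open image.
\end{thm}

We need the corresponding statement for an arbitrary $\Sigma$. It is well known to follow from Theorem~\ref{thm.mochizuki}; we supply the argument.

\begin{cor} \label{cor.open}
Let $\Sigma$ be a non-empty set of primes and $K/k$ be a finitely generated extension. Then every section $s \colon G_K \to \Pi$ with open image is geometric.
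\end{cor}

\begin{proof}
Let $\Omega \supset \cl{k}$ be the Galois extension of $k(X)$ with group $\Pi$. The section $s$ comes from a $K$-point lying over the generic point of $X$ if and only if there is a $\cl{k}$-embedding $j \colon \Omega \to \cl{K}$ such that
\begin{equation} \label{e.equivariant}
\sigma \circ j = j \circ s(\sigma)
\end{equation}
for every $\sigma \in G_K$. The point is then given by the restriction of $j$ to $k(X)$.

Fix $\ell \in \Sigma$. For an open normal subgroup $W \subset \Pi$, let $\Omega_W$ be the fixed field of $W \cap \Delta$, and let $\Omega'_W$ be the maximal pro-$\ell$ Galois extension of $\Omega_W$ in $\Omega$. Both fields are preserved by $\Pi$. Call a $\cl{k}$-embedding $j \colon \Omega'_W \to \cl{K}$ \emph{admissible} if~\eqref{e.equivariant} holds for all $\sigma$ in some open subgroup of $G_K$.

\smallskip
{\bf Claim:} Admissible embeddings exist, and any two of them agree on $\Omega_W$.

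\smallskip
Let $L/K$ be any finite extension with $s(G_L) \subset W$, and set $k' = L \cap \cl{k}$. The preimage of $G_{k'}$ in $W$ contains $s(G_L)$, so it surjects onto $G_{k'}$. It therefore defines a hyperbolic curve $Y$ over $k'$. We have $\cl{k}(Y) = \Omega_W$, and $\Gal(\Omega'_W/k'(Y))$ is the geometrically pro-$\ell$ fundamental group of $Y$. The restriction of $s$ to $G_L$ induces a section of this group with open image. By the surjectivity in Theorem~\ref{thm.mochizuki}, an admissible embedding exists. Given two admissible embeddings, choose $L$ so that both satisfy~\eqref{e.equivariant} on $G_L$. They define points of $Y(L) \setminus Y(k')$ with the same section. By the injectivity in Theorem~\ref{thm.mochizuki} they agree on $k'(Y)$, and hence on $\Omega_W$. This proves the claim.

Let $j_W \colon \Omega_W \to \cl{K}$ be the common restriction of the admissible embeddings. If $j$ is admissible and $\tau \in G_K$, then $\tau \circ j \circ s(\tau)^{-1}$ is again an admissible $\cl{k}$-embedding. By the claim, $j_W$ satisfies~\eqref{e.equivariant} for every $\sigma \in G_K$. If $W_1 \subset W$, then $\Omega'_W \subset \Omega'_{W_1}$, and an admissible embedding of $\Omega'_{W_1}$ restricts to an admissible embedding of $\Omega'_W$. Thus $j_{W_1}$ extends $j_W$. Since $\Omega$ is the union of the fields $\Omega_W$, the maps $j_W$ combine to give the required embedding of $\Omega$.
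\end{proof}

\section{Proof of Theorem~\ref{thm.main}}
\label{sect.proof-main}

\begin{reduction} \label{red.main}
It suffices to prove part (b).
\end{reduction}

\begin{proof}
Let $s$ be the section over $K = k(X)$ given by the generic point. It maps $G_{K\cl{k}}$ onto $\Delta$. For $V \neq \Delta$, the reduction $s_V$ is therefore non-trivial on $G_{K\cl{k}}$, and does not descend to an algebraic extension of $k$. Hence $\fed(\Pi) \geqslant \fced(\Pi) \geqslant 1$.

Now assume (b), and let $s$ be a section over a finitely generated extension $K/k$. If $s$ is constant, it descends to $K \cap \cl{k}$, so $\ed(s) = 0$. If $s$ is geometric, it descends to the residue field of a point of $X$, so $\ed(s) \leqslant 1$. In both cases $\ed(s_V) \leqslant \ed(s) \leqslant 1$ for every $V$. This proves (a) when $X$ is projective.

It remains to show that $\ed(s_V) \leqslant 1$ when $s(G_K) \subset D_c$ for some cusp $c$. The image of $D_c$ in $G_k$ is $G_{k_c}$, where $k_c \subset \cl{k}$ is the field of definition of the cusp of $X_{\cl{k}}$ below $c$. In particular, $k_c \subset K$. A compatible system of roots of a uniformizer at this cusp gives a splitting $D_c = I_c \rtimes G_{k_c}$, so $s$ is given by a $1$-cocycle $G_K \to I_c$. We have $I_c/(I_c \cap V) \simeq \mu_n$ for some $n$, and the class of $s_V$ depends only on the class of this cocycle in
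\[ H^1(K, \mu_n) = K^*/K^{*n}. \]
If the latter is represented by $u \in K^*$, then $s_V$ descends to $k_c(u)$. This field has transcendence degree $\leqslant 1$ over $k$.
\end{proof}

We turn to part (b). Let $s \colon G_K \to \Pi$ be a section, where $K/k$ is finitely generated, and set $N = s(G_{K\cl{k}})$. The group $s(G_K)$ normalizes $N$ and has open image in $G_k$. Thus $N$ is stable.

If $N = 1$, then $s$ is constant. If $N \neq 1$ and all the groups $N_{U, \ell}$ are trivial, then $s$ is cuspidal by Lemma~\ref{lem.cusps}. In the remaining case Lemma~\ref{lem.genus} provides $U$ and $\ell$ such that
\[ g_U \geqslant 2 \quad \text{and} \quad N_{U, \ell} \neq 1. \]
We will show that $s$ is then geometric.

Choose $\Pi_U$ as in Section~\ref{sect.stable}, and let $L/K$ be the finite extension with $G_L = s^{-1}(\Pi_U)$. Then $s(G_{L\cl{k}}) = N \cap U$. Set $k' = L \cap \cl{k}$. By resolution of singularities, $L$ is the function field of a smooth projective geometrically connected variety over $k'$. Let $B$ be the base change of this variety to $\cl{k}$, so that $\cl{k}(B) = L\cl{k}$.

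Extension results like the next lemma are usually proved by means of weights; see~\cite{stix, bresciani-ed}. Here the lemma follows directly from our results on stable subgroups.

\begin{lem} \label{lem.divisors}
Let $V$ be an open subgroup with $N \cap U \subset V \subset U$. Then the composition
\[ \psi_V \colon G_{L\cl{k}} \stackrel{s}{\longrightarrow} V \longrightarrow P_{\ell}(V) \]
factors through $\pi_1(B)$.
\end{lem}

\begin{proof}
Let $E \subset B$ be a prime divisor, $w$ be an extension to $\cl{K}$ of the valuation of $L\cl{k}$ defined by $E$, and $I_w \subset G_{L\cl{k}}$ be the inertia group of $w$. By purity of the branch locus~\cite[X, 3.1]{sga1}, it suffices to show that $\psi_V(I_w) = 1$ for all such $E$ and $w$.

The residue characteristic is $0$, so $I_w$ is procyclic. The stabilizer of $E$ in $\Gal(L\cl{k}/L) = G_{k'}$ is open. Since $G_{L\cl{k}}$ permutes the extensions of the valuation transitively, every element of this stabilizer lifts to an element of $G_L$ which fixes $w$, and hence normalizes $I_w$. Thus $s(I_w)$ is a stable subgroup of $\Delta$, contained in $V$.

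By Lemma~\ref{lem.stable}, $\psi_V(I_w)$ is a stable procyclic subgroup of $P_{\ell}(V)$. It is not open, because $g_V \geqslant 2$. By Lemma~\ref{lem.specialization} it is trivial.
\end{proof}

The group $\pi_1(B)$ is generated by a finite number $d$ of elements; see~\cite[X, 2.9]{sga1}. By Lemma~\ref{lem.divisors}, so is the image $N_{V, \ell}$ of $\psi_V$, and $d$ does not depend on $V$. Proposition~\ref{prop.open} shows that $N$ is open in $\Delta$. Therefore $s(G_K)$ is open in $\Pi$, and $s$ is geometric by Corollary~\ref{cor.open}. Theorem~\ref{thm.main} is proved. \qed

\section{The Hom conjecture}
\label{sect.hom}

In this section $X$ is a projective hyperbolic curve over $k$, and $T$ is a smooth geometrically connected variety over $k$. Let $\Sec(T)$ be the set of $\Delta$-conjugacy classes of continuous homomorphisms $\pi_1(T) \to \Pi$ over $G_k$, and let
\[ \kappa_T \colon \Hom_k(T, X) \longrightarrow \Sec(T) \]
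be the natural map. For $\Sigma$ the set of all primes, Grothendieck's Hom conjecture~\cite{grothendieck} asserts that $\kappa_T$ is bijective. The section conjecture is the case $T = \operatorname{Spec}(k)$.

Mochizuki's theorem matches the dominant morphisms with the open homomorphisms, and says nothing about the other elements of $\Sec(T)$. Bresciani~\cite[Theorem C]{bresciani-hom} deduced the Hom conjecture for $X$ from the section conjecture for $X$ over all finitely generated extensions of $k$. M.~Sa\"idi~\cite{saidi} showed that, if the section conjecture holds over all number fields, then it holds over finitely generated fields for curves defined over a number field. Theorem~\ref{thm.main} describes $\Sec(T)$ without any such assumption.

\begin{thm} \label{thm.hom}
Let $\Sigma$ be a non-empty set of primes, and set $K = k(T)$. Then

\smallskip
(a) the natural map $\Sec(k) \sqcup \big( X(K) \setminus X(k) \big) \to \Sec(K)$ is bijective.

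\smallskip
(b) The natural map
\[ \Sec(k) \sqcup \{ \text{dominant $k$-morphisms $T \to X$} \} \longrightarrow \Sec(T) \]
is bijective.
\end{thm}

\begin{proof}
(a) Since $k$ is algebraically closed in $K$, the map $G_K \to G_k$ is surjective. Hence $\Sec(k)$ maps bijectively onto the set of classes of constant sections over $K$. Fix $\ell \in \Sigma$. By Theorem~\ref{thm.mochizuki}, the points of $X(K) \setminus X(k)$ give distinct classes of non-constant sections already in the geometrically pro-$\ell$ quotient of $\Pi$. This proves injectivity. Surjectivity follows from Theorem~\ref{thm.main}(b), because $X$ has no cusps.

\smallskip
(b) The map $G_K \to \pi_1(T)$ is surjective, so $\Sec(T) \to \Sec(K)$ is injective. A rational map from a smooth variety to a smooth projective curve of positive genus is a morphism. Hence the dominant morphisms $T \to X$ correspond to the points of $X(K) \setminus X(k)$. The bijection of part (a) thus factors through the injection $\Sec(T) \to \Sec(K)$, and (b) follows.
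\end{proof}

Since $\Hom_k(T, X) = X(K)$ is the disjoint union of $X(k)$ and the set of dominant morphisms, we obtain the following.

\begin{cor} \label{cor.hom}
If one of the maps $\kappa_k$, $\kappa_{k(T)}$ and $\kappa_T$ is bijective, then so are the other two. In particular, the Hom conjecture holds for $X$ if and only if the section conjecture holds for $X$ over the single field $k$. \qed
\end{cor}

\begin{rmk}
Let $\Sigma$ be the set of all primes. Suppose that $k \subset \mathbb R$ and $X(\mathbb R) = \emptyset$. Then $\Sec(k) = \emptyset$ by the real section theorem; see~\cite[Section 3]{mochizuki-topics}. By Corollary~\ref{cor.hom}, $X$ satisfies the Hom conjecture for every $T$, and it satisfies the section conjecture over every finitely generated extension of $k$ in which $k$ is algebraically closed. Granting the results announced in~\cite{openai}, the same conclusions hold for the modular curves $X_0(n)$ and $X_1(n)$ of genus $\geqslant 2$ over $\Q$.
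\end{rmk}

\end{document}
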